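\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\proofof}[1]{\medskip\noindent{\sc Proof of #1:}}
\newcommand{\done}{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\title[Large Deviation Bounds]{Large Deviation Bounds for Quantum Lattice Systems
at All Temperatures and under Irreversible Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that macroscopic observables of quantum spin systems deviate from their
equilibrium values with a probability that is exponentially small in the volume, in
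any dimension and at any positive temperature. The bound persists under local
irreversible dynamics, and holds in the stationary state of such a dynamics if it is
ergodic. We also show that the full large deviation principle can fail for
finite volume Gibbs states in two dimensions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If an extensive quantity, such as the magnetization, is measured in a large system
in a single thermal phase, a result that is macroscopically wrong should occur with
probability at most $e^{-c|\Lambda|}$, where $|\Lambda|$ is the volume. For classical
spins this follows from the differentiability of the pressure, because the generating
function of the observable $M$ is a ratio of partition functions. For quantum spins
one has to estimate $\Tr e^{-\beta H}e^{tM}$, whereas the pressure controls
$\Tr e^{-\beta H+tM}$. The Golden-Thompson inequality compares the two in the
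wrong direction.

Large deviations of quantum spin systems have therefore been studied under additional
hypotheses. They are understood at high temperature
\cite{netocny,lenci,kuwahara}, in one dimension \cite{hmo,ogata}, for classical
observables in asymptotically decoupled states \cite{orb}, and for some weakly
perturbed ground states \cite{deroeck}. In $\nu$ dimensions, exponential clustering
gives a bound with $|\Lambda|^{1/(\nu+1)}$ in the exponent \cite{anshu}. Tasaki
\cite{tasaki} based his theory of thermalization on the bound of volume order, which
he calls the thermodynamic bound. It is expected to hold whenever there is a single
phase, and he verified it in special cases. To our knowledge, two questions have
remained open for $\nu\geq2$: whether this bound holds in general, and whether Gibbs
states always satisfy a large deviation principle.

We answer the first question affirmatively and the second negatively. The
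affirmative answer also completes the Gibbs variational principle: a translation
invariant state is an equilibrium state if and only if its relative entropy density
with respect to a KMS state vanishes. The `if' part was known in one dimension and at
high temperature, see \cite{hiaipetz,jpt}. Jak\v{s}i\'c, Pillet and Tauber \cite{jpt}
obtain it there from the weak Gibbs property of KMS states. We show that this
stronger property fails for a nearest neighbor interaction on $\Z^2$.

We then extend the bound to states out of equilibrium. For unitary evolution of a
product state in arbitrary dimension, concentration of volume order was proved for
short times in \cite{wild}. We treat any finite time, any initial KMS state, and any
translation invariant generator of Lindblad form with finite range, as well as the
stationary states of ergodic generators without detailed balance. Classical
counterparts can be found in \cite{ccr}, and other static consequences of quantum
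mixing in \cite{rosa}.

The dynamical results rest on an idea of Nachtergaele, Vershynina and Zagrebnov
\cite{nvz}, whose work extends \cite{lr,poulin}. Their Lieb-Robinson bound applies to
every local completely bounded map that annihilates the identity, and in particular
to the terms of the generator. The evolutions in two volumes can then be compared
without inverting either of them. We make this comparison for the exponential of an
extensive observable. Norm estimates are useless for such an operator, so we make it
in the operator order. The error is governed by the dissipation function that
\cite{nvz} uses to prove positivity. The equilibrium estimate needs no propagation
bound. There we regard $e^{tM/2}$ as a jump operator and estimate the energy that the
jump adds to the system.

Section \ref{sec:setup} contains the definitions and the four theorems. The
equilibrium estimate, Theorem \ref{thm:static}, is proved in Section
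\ref{sec:static}. Section \ref{sec:propagation} contains the comparison of
exponentials, from which we derive Theorems \ref{thm:time} and \ref{thm:steady} in
Section \ref{sec:dynamics}. The counterexamples of Theorem \ref{thm:failure} are
constructed in Section \ref{sec:failure}.

\section{Setup and main results}\label{sec:setup}

Each site of $\Z^\nu$ carries the Hilbert space ${\mathbb C}^q$. We write $\cA_X$ for
the observables of a finite set $X$, $\cA$ for the quasi-local algebra, and $\tau_x$
for the translations. Let $B_n=\{x:|x|_\infty\leq n\}$. The density matrix of the
restriction of a state $\varphi$ to $\cA_X$ is $\varphi_X$. Limits in $\Lambda$ are
taken along the cubes $\Lambda=\{0,\dots,\ell-1\}^\nu$, $\ell\to\infty$.

All interactions in this paper are self-adjoint, translation invariant and of finite
range. Fix an interaction $\Phi$ and $0<\beta<\infty$. Let $k_0$ bound the size of the
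sets $X$ with $\Phi(X)\neq0$, and put
$$
\|\Phi\|=\sum_{X\ni0}\|\Phi(X)\|,\qquad H_\Lambda=\sum_{X\subset\Lambda}\Phi(X),\qquad
\rho_\Lambda=\frac{e^{-\beta H_\Lambda}}{\Tr e^{-\beta H_\Lambda}}.
$$
We also write $\rho_\Lambda(A)=\Tr\rho_\Lambda A$. The sum of the $\Phi(X)$ for which
$X$ meets both $\Lambda$ and its complement is $W_\Lambda$. For local $A$ we set
$[H,A]=\sum_X[\Phi(X),A]$. A KMS state means a $\beta$-KMS state for this derivation.
It need not be translation invariant.

A \emph{macroscopic observable} is given by a second interaction $\Theta$. The
observable and its density are
$$
M_\Lambda=\sum_{X\subset\Lambda}\Theta(X),\qquad m=\sum_{X\ni0}\frac{\Theta(X)}{|X|}.
$$
For $\Theta=\Phi$ the density is denoted by $e_\Phi$. For self-adjoint
$B\in\cA_\Lambda$ define
$$
P_\Lambda(B)=\log\Tr e^{-\beta H_\Lambda+B}-\log\Tr e^{-\beta H_\Lambda}.
$$
For self-adjoint $m\in\cA$, let $p(m)$ be the maximum of
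$s(\varphi)-\beta\varphi(e_\Phi)+\varphi(m)$ over translation invariant states, where
$s$ is the mean entropy, and let $P(m)=p(m)-p(0)$. The maximizers for $m=0$ form the
compact convex set $\cE$ of equilibrium states. The possible equilibrium values of $m$
form the interval
$$
I(m)=\{\varphi(m):\varphi\in\cE\}.
$$
We use the following standard facts \cite{br,israel}:
\begin{equation}\label{pressure}
\lim_\Lambda\frac{P_\Lambda(tM_\Lambda)}{|\Lambda|}=P(tm),\quad
|P(m)-P(m')|\leq\|m-m'\|,\quad \lim_{t\downarrow0}\frac{P(tm)}{t}=\max I(m).
\end{equation}

A self-adjoint operator is \emph{$(k,J)$-local} if it is a finite sum of terms with
supports of at most $k$ sites, and the norms of the terms acting on any one site add
up to at most $J$. Every $M_\Lambda$ is $(k,J)$-local with $k$ and $J$ independent of
$\Lambda$. Our first result is a reverse Golden-Thompson inequality.

\begin{theorem}\label{thm:static}
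Let $M\in\cA_\Lambda$ be $(k,J)$-local with $k\geq k_0$, and let $|t|\leq1/(2kJ)$. Then
\begin{equation}\label{reverse}
0\leq\log\rho_\Lambda(e^{tM})-P_\Lambda(tM)\leq2\beta\|\Phi\|(kJt)^2|\Lambda|.
\end{equation}
The same holds with any KMS state $\omega$ in place of $\rho_\Lambda$, if each of the
two bounds is relaxed by $2\beta\|W_\Lambda\|$.
\end{theorem}

The error is of second order in $t$, so the generating function has the same
one-sided derivatives at $t=0$ as the pressure. This is enough for a large deviation
bound. For a closed interval $I$, let $\Pi_\epsilon(M,I)$ be the spectral projection
of $M/|\Lambda|$ onto the points at distance at least $\epsilon$ from $I$. We denote
relative entropy by $S(\,\cdot\,|\,\cdot\,)$, with
$S(\sigma|\varrho)=\Tr\sigma(\log\sigma-\log\varrho)$.

\begin{corollary}\label{cor}
Let $\omega$ be a KMS state.

\noindent(i) For every macroscopic observable and every $\epsilon>0$ there is $c>0$
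such that, for all large cubes,
$$
\rho_\Lambda\big(\Pi_\epsilon(M_\Lambda,I(m))\big)\leq e^{-c|\Lambda|},\qquad
\omega\big(\Pi_\epsilon(M_\Lambda,I(m))\big)\leq e^{-c|\Lambda|}.
$$
(ii) A translation invariant state $\varphi$ belongs to $\cE$ if and only if
$$
\liminf_\Lambda|\Lambda|^{-1}S(\varphi_\Lambda|\omega_\Lambda)=0.
$$
(iii) For $|t|\leq1/(2k_0\|\Phi\|)$,
\begin{equation}\label{energy}
\lim_\Lambda|\Lambda|^{-1}\log\omega(e^{tH_\Lambda})=P(te_\Phi).
\end{equation}
\end{corollary}

When $I(m)$ is a point, (i) is the thermodynamic bound. It passes to every sequence
of states dominated by $e^{o(|\Lambda|)}\rho_\Lambda$, which is how one obtains the
microcanonical version \cite{tasaki}. No clustering is assumed, so critical points
are included.

We now turn to dynamics.

\begin{assumption}\label{ass}
The generator is $\cL=\sum_x\Psi_x$, where $\Psi_x=\tau_x\Psi_0\tau_{-x}$ and
$$
\Psi_0(A)=i[h,A]+\sum_{a=1}^N\Big(L_a^*AL_a-\frac12\{L_a^*L_a,A\}\Big),
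\qquad h=h^*,\ L_a\in\cA_{B_r}.
$$
\end{assumption}

No relation between $\cL$ and $\Phi$ is required, and the $L_a$ may vanish. Let
$\cL_Y$ be the sum of the $\Psi_x$ with $x+B_r\subset Y$. We use two results from
\cite[Theorems 2 and 3]{nvz}. First, for each local $m$ there are $C,v>0$ such that
\begin{equation}\label{lr}
\|\cK(e^{s\cL_Y}(m))\|\leq C\|\cK\|_{\rm cb}\,e^{vs-d(0,X)},\qquad s\geq0,
\end{equation}
for all finite $Y$ containing the support of $m$, all $X\subset Y$, and all linear
maps $\cK$ on $\cA_X$ with $\cK(\one)=0$. Second, as $Y\uparrow\Z^\nu$, the maps
$e^{s\cL_Y}$ converge strongly to a semigroup $\gamma_s$ of unital completely positive
maps on $\cA$.

In the next two theorems, $m$ is local and self-adjoint, and
$\Sigma_\Lambda(m)=\sum_{x\in\Lambda}\tau_x(m)$.

\begin{theorem}\label{thm:time}
Under Assumption \ref{ass}, for every $T\geq0$ there is a constant $C_T$ such that,
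for all KMS states $\omega$ and all real $t$,
\begin{equation}\label{time}
\limsup_\Lambda\Big|\frac1{|\Lambda|}\log\omega\big(\gamma_T(e^{t\Sigma_\Lambda(m)})\big)
-P(t\gamma_T(m))\Big|\leq C_Tt^2.
\end{equation}
For every $\epsilon>0$ there is $c>0$ such that, for all large cubes,
$$
\omega\circ\gamma_T\big(\Pi_\epsilon(\Sigma_\Lambda(m),I(\gamma_T(m)))\big)\leq e^{-c|\Lambda|}.
$$
\end{theorem}

\begin{theorem}\label{thm:steady}
Under Assumption \ref{ass}, suppose that $\|\gamma_s(m)-\bar m\one\|\to0$ as
$s\to\infty$, for some number $\bar m$. For every $\epsilon\in(0,1]$ there are
$c>0$, $T$ and $\ell_0$ such that
$$
\varphi\circ\gamma_s\big(\Pi_\epsilon(\Sigma_\Lambda(m),\{\bar m\})\big)\leq2e^{-c|\Lambda|}
$$
for all states $\varphi$, all $s\geq T$ and all $\ell\geq\ell_0$. In particular, the
bound holds in every stationary state. If $\gamma_s(m)$ converges exponentially fast,
one can take $c=\epsilon^2/C$ and $T,\ell_0\leq C\log(2/\epsilon)$, with $C$
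independent of $\epsilon$.
\end{theorem}

One might hope to improve Corollary \ref{cor}(i) to a large deviation principle, and
to remove the restriction on $t$ in (iii). Both improvements hold for classical spins.
Neither holds in general for quantum spins. Following \cite{jpt}, we call $\omega$
\emph{weak Gibbs} for $\Phi$ if
$e^{-o(|\Lambda|)}\rho_\Lambda\leq\omega_\Lambda\leq e^{o(|\Lambda|)}\rho_\Lambda$.

\begin{theorem}\label{thm:failure}
Let $\nu=2$ and $512<t\leq\beta$.

\noindent(i) There is a nearest neighbor interaction $\Phi$, with $q=3$, such that
every KMS state $\omega$ satisfies
$$
\liminf_\Lambda|\Lambda|^{-1}\log\omega(e^{tH_\Lambda})>P(te_\Phi).
$$
No KMS state is weak Gibbs for $\Phi$.

\noindent(ii) There are interactions $\Phi$ and $\Theta$, with $q=4$, such that
$|\Lambda|^{-1}\log\rho_\Lambda(e^{tM_\Lambda})$ does not converge. The distributions
of $M_\Lambda/|\Lambda|$ in the states $\rho_\Lambda$ satisfy no large deviation
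principle at speed $|\Lambda|$.
\end{theorem}

The interactions do not depend on $\beta$ or $t$. In both examples, a boundary term
changes the logarithm of the generating function by an amount proportional to the
volume. The mechanism is the growth of local operators in imaginary time found by
Bouch \cite{bouch}. Part (ii) concerns the finite volume formulation of the problem,
which is that of \cite{netocny}. We do not decide whether the limiting generating
function always exists for small $t$, or whether it always exists in an infinite
volume KMS state.

\section{Equilibrium states}\label{sec:static}

We begin with a standard estimate. Let $M$ be $(k,J)$-local, let $A$ be supported on
at most $k$ sites, and write $\ad_M=[M,\cdot\,]$. Each term in the expansion of
$\ad_M^j(A)$ is supported on at most $(j+1)k$ sites, so the next commutator costs a
factor of at most $2J(j+1)k$. Hence
\begin{equation}\label{nested}
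\|\ad_M^n(A)\|\leq n!\,(2kJ)^n\|A\|.
\end{equation}
The main step is a bound on the relative entropy of the state after a jump.

\begin{lemma}\label{lem:jump}
Let $\varrho$ be a faithful density matrix, let $a>0$ satisfy $\Tr\varrho a^2=1$, and
put $\sigma=a\varrho a$. Then
$$
S(\sigma|\varrho)\leq\Tr\sigma\log a^2+\Tr\varrho\,a[-\log\varrho,a].
$$
\end{lemma}

\begin{proof}
The density matrix $\sigma'=\varrho^{1/2}a^2\varrho^{1/2}$ has the same eigenvalues as
$\sigma$. With $K=-\log\varrho$ it follows that
$$
S(\sigma|\varrho)-S(\sigma'|\varrho)=\Tr(\sigma-\sigma')K=\Tr\varrho(aKa-a^2K)
=\Tr\varrho\,a[K,a].
$$
Let $a=\sum_ja_j\Pi_j$ be the spectral decomposition, $p_j=\Tr\varrho\Pi_j$, and
$\varrho_j=\varrho^{1/2}\Pi_j\varrho^{1/2}/p_j$. The channel $j\mapsto\varrho_j$ sends
the probability vectors $(p_j)$ and $(p_ja_j^2)$ to $\varrho$ and $\sigma'$. By
monotonicity of the relative entropy,
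$S(\sigma'|\varrho)\leq\sum_jp_ja_j^2\log a_j^2=\Tr\sigma\log a^2$.
\end{proof}

For KMS states we need two known facts, see \cite[Section 6.2]{br} and
\cite{ohyapetz}. The relative entropy of two states on $\cA$ is the supremum of the
relative entropies of their restrictions to finite sets. Moreover, a KMS state
$\omega$ is faithful and satisfies the Gibbs condition: for every finite set
$\Lambda$, its perturbation by $\beta W_\Lambda$ is a product state
$\rho_\Lambda\otimes\omega'$. The formula for the relative entropy with respect to a
perturbed state then gives
$|S(\varphi|\omega)-S(\varphi|\rho_\Lambda\otimes\omega')|\leq2\beta\|W_\Lambda\|$
whenever one of the two entropies is finite. By monotonicity, for all states $\varphi$
on $\cA$ and all density matrices $\sigma$ on $\Lambda$,
\begin{align}
S(\varphi_\Lambda|\rho_\Lambda)&\leq S(\varphi|\omega)+2\beta\|W_\Lambda\|,\label{gibbs1}\\
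S(\sigma|\omega_\Lambda)&\leq S(\sigma\otimes\omega'|\omega)
\leq S(\sigma|\rho_\Lambda)+2\beta\|W_\Lambda\|.\label{gibbs2}
\end{align}

\begin{lemma}\label{lem:main}
For self-adjoint $B\in\cA_\Lambda$ put
\begin{equation}\label{heat}
Q(B)=\sum_X\big(\cosh(\tfrac12\ad_B)-1\big)\Phi(X).
\end{equation}
Then every KMS state satisfies
$$
-2\beta\|W_\Lambda\|\leq\log\omega(e^B)-P_\Lambda(B)\leq\beta\|Q(B)\|+2\beta\|W_\Lambda\|.
$$
The same holds for $\rho_\Lambda$ without the terms containing $W_\Lambda$, and with the
sum \eqref{heat} restricted to $X\subset\Lambda$.
\end{lemma}

\begin{proof}
Recall that $P_\Lambda(B)=\max_\sigma\big(\Tr\sigma B-S(\sigma|\rho_\Lambda)\big)$. The
same variational formula for $\omega_\Lambda$, together with the Golden-Thompson
inequality, gives $\log\omega(e^B)\geq\Tr\sigma B-S(\sigma|\omega_\Lambda)$ for all
$\sigma$. The lower bound now follows from \eqref{gibbs2}.

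For the upper bound, let $a=e^{B/2}/\omega(e^B)^{1/2}$ and
$\varphi=\omega(a\,\cdot\,a)$. Take a finite $Y\supset\Lambda$ and put
$\varrho=\omega_Y$. We claim that
\begin{equation}\label{jensen}
\Tr\varrho\,a[-\log\varrho,a]\leq\beta\,\omega(a[H,a]).
\end{equation}
The argument is that of Petz's proof of monotonicity \cite{ohyapetz}. Let
$(\pi,\Omega)$ be the GNS representation of $\omega$, and $\Delta$ its modular operator.
The KMS condition gives $-(\log\Delta)\pi(a)\Omega=\beta\pi([H,a])\Omega$. On $\cA_Y$
with the Hilbert-Schmidt product, define $\Delta_Y(\xi)=\varrho\xi\varrho^{-1}$ and the
isometry $V(A\varrho^{1/2})=\pi(A)\Omega$. For $\zeta=A\varrho^{1/2}$, both
$\|\Delta_Y^{1/2}\zeta\|^2$ and $\|\Delta^{1/2}V\zeta\|^2$ equal $\omega(AA^*)$. Thus,
for $\lambda>0$,
$$
\langle\xi,(\Delta_Y+\lambda)^{-1}\xi\rangle
=\sup_\zeta\big(2\,{\rm Re}\langle V\xi,V\zeta\rangle-\|(\Delta+\lambda)^{1/2}V\zeta\|^2\big)
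\leq\langle V\xi,(\Delta+\lambda)^{-1}V\xi\rangle.
$$
Taking $\xi=a\varrho^{1/2}$ and using
$-\log x=\int_0^\infty\big((x+\lambda)^{-1}-(1+\lambda)^{-1}\big)d\lambda$, we obtain
\eqref{jensen}.

Since $\omega([H,a^2])=0$, the right side of \eqref{jensen} is $\beta$ times the rate at
which the Lindblad generator with jump operator $a$ increases the energy:
$$
\omega(a[H,a])=\sum_X\omega\Big(a\Phi(X)a-\frac12\{a^2,\Phi(X)\}\Big)=-\varphi(Q(B)).
$$
In the last step we used $\{a^2,A\}=a(aAa^{-1}+a^{-1}Aa)a$. Apply Lemma \ref{lem:jump}
and take the supremum over $Y$. The result is
$$
S(\varphi|\omega)\leq\varphi(B)-\log\omega(e^B)+\beta\|Q(B)\|.
$$
On the other hand, \eqref{gibbs1} gives
$S(\varphi|\omega)\geq\varphi(B)-P_\Lambda(B)-2\beta\|W_\Lambda\|$. The two inequalities
prove the upper bound. For $\rho_\Lambda$ we apply Lemma \ref{lem:jump} directly to
$\varrho=\rho_\Lambda$. In that case \eqref{jensen} is an identity, with $H_\Lambda$ in
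place of $H$.
\end{proof}

\proofof{Theorem \ref{thm:static}}
Only sets $X$ that meet $\Lambda$ contribute to $Q(tM)$. By \eqref{nested},
$$
\|Q(tM)\|\leq|\Lambda|\,\|\Phi\|\sum_{n\geq1}(kJt)^{2n}\leq2|\Lambda|\,\|\Phi\|(kJt)^2 .
$$
The same bound holds for the restricted sum. Insert this in Lemma \ref{lem:main}.
\done

\proofof{Corollary \ref{cor}}
By Theorem \ref{thm:static} and \eqref{pressure}, as $t\downarrow0$,
\begin{equation}\label{slope}
\limsup_\Lambda|\Lambda|^{-1}\log\omega(e^{tM_\Lambda})\leq P(tm)+Ct^2=t\max I(m)+o(t),
\end{equation}
and likewise for $\rho_\Lambda$. Fix $t>0$ for which the last term is at most
$t\epsilon/2$. By Chebyshev's inequality, the probability that
$M_\Lambda/|\Lambda|\geq\max I(m)+\epsilon$ is at most
$\exp(-t\epsilon|\Lambda|/2+o(|\Lambda|))$. Applying this also to $-\Theta$ proves (i).

If $\varphi\in\cE$, then $S(\varphi_\Lambda|\rho_\Lambda)=o(|\Lambda|)$, and
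\eqref{gibbs2} gives $S(\varphi_\Lambda|\omega_\Lambda)=o(|\Lambda|)$. If
$\varphi\notin\cE$, the Hahn-Banach theorem gives a local self-adjoint observable that
separates $\varphi$ from $\cE$. Its translates define an interaction $\Theta$ with
$\varphi(m)>\max I(m)$. We have
$S(\varphi_\Lambda|\omega_\Lambda)\geq t\varphi(M_\Lambda)-\log\omega(e^{tM_\Lambda})$.
By \eqref{slope}, for small $t>0$ the right side is eventually at least a positive
multiple of $|\Lambda|$. This proves (ii).

For $B=tH_\Lambda$, the terms of \eqref{heat} with $X\subset\Lambda$ sum to zero. By
\eqref{nested} the others contribute $O(\ell^{\nu-1})$, which proves (iii).
\done

Part (iii) is close in spirit to the bounds on energy distributions in \cite{akl}.

\section{Propagation of exponential moments}\label{sec:propagation}

Enlarge $r$, if necessary, so that $r\geq1$ and $m\in\cA_{B_r}$. In this section,
constants $C$ depend only on $\nu$, $m$ and the generator. Fix $T\geq0$ and an integer
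$R\geq2r$, and set
$$
g_s=e^{s\cL_{B_R}}(m),\qquad G_s=\Sigma_\Lambda(g_s),\qquad 0\leq s\leq T.
$$
Then $G_s$ is $(k,J)$-local with $k=|B_R|$ and $J=|B_R|\|m\|$, so $kJ\leq CR^{2\nu}$.

Let $E_n:\cA\to\cA_{B_n}$ be the normalized partial trace. Taking $\cK={\rm id}-E_n$ in
\eqref{lr} gives
\begin{equation}\label{tail}
\|g_s-E_ng_s\|\leq Ce^{vs-n}.
\end{equation}
At most $CR^\nu$ terms of $\cL-\cL_{B_R}$ act on $B_R$, and each of them annihilates
$E_{R-2r}g_s$. As in \cite{nvz}, this estimate and Duhamel's formula yield
\begin{equation}\label{eta}
\|\dot g_s-\cL g_s\|\leq\eta,\qquad\|g_s-\gamma_s(m)\|\leq\eta,\qquad
\text{where }\eta=CR^\nu e^{vT-R}.
\end{equation}

We also need commutator bounds that do not grow with $R$. For a local observable $g$,
let $g^{(0)}$ be the traceless part of $E_0g$, let $g^{(n)}=E_ng-E_{n-1}g$ for $n\geq1$,
and define
$$
\|g\|_*=\sum_{n\geq0}|B_n|^2\|g^{(n)}\|.
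$$
Let $A\in\cA_X$. At most $|X||B_n|$ translates of $g^{(n)}$ fail to commute with $A$,
and each of the commutators is supported on at most $2|X||B_n|$ sites. Therefore, with
$G=\Sigma_\Lambda(g)$,
\begin{equation}\label{star}
\|\ad_G(A)\|\leq2|X|\,\|g\|_*\|A\|,\qquad\|\ad_G^2(A)\|\leq8|X|^2\|g\|_*^2\|A\|.
\end{equation}

\begin{lemma}\label{lem:exp}
If $\ell\geq R$ and $|t|\leq1/(4kJ)$, then
$$
e^{-\theta|\Lambda|}e^{tG_T}\leq\gamma_T\big(e^{t\Sigma_\Lambda(m)}\big)
\leq e^{\theta|\Lambda|}e^{tG_T},
$$
where
\begin{equation}\label{theta}
\theta=C\Big(|t|T\eta+t^2\int_0^T\|g_s\|_*^2\,ds+|t|^3TR^{6\nu}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For local $A$ we have $\frac{d}{ds}\gamma_s(A)=\gamma_s(\cL A)$, as one sees by taking
the limit in the integral form of the finite volume equation. Given a state $\varphi$,
the positive function $f(s)=\varphi\big(\gamma_{T-s}(e^{tG_s})\big)$ thus satisfies
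$$
f'(s)=\varphi\big(\gamma_{T-s}(e^{tG_s/2}Z_se^{tG_s/2})\big),\qquad
Z_s=e^{-tG_s/2}\big((\partial_s-\cL)e^{tG_s}\big)e^{-tG_s/2}.
$$
The operator $Z_s$ is self-adjoint and the map $\gamma_{T-s}$ is positive, so
$|f'(s)|\leq\|Z_s\|f(s)$. As $\varphi$ is arbitrary, it suffices to prove
$\int_0^T\|Z_s\|ds\leq\theta|\Lambda|$.

Drop the index $s$ and let $\delta=t\ad_G$. The time derivative contributes
$$
t\int_{-1/2}^{1/2}e^{u\delta}(\dot G)\,du=t\dot G+O\big(|t|(kJt)^2|\Lambda|\big)
$$
to $Z$. Here odd powers of $\delta$ integrate to zero, and we used \eqref{nested} and
$\|\dot g_s\|\leq\|\cL_{B_R}m\|\leq C$. The contribution of $\Psi_0$ to $-Z$ is
\begin{equation}\label{tilted}
-2i\sinh(\delta/2)(h)+\sum_a\Big(\big(e^{\delta/2}L_a\big)^*\big(e^{\delta/2}L_a\big)
-\cosh(\delta/2)(L_a^*L_a)\Big).
\end{equation}
We expand this in powers of $\delta$. The constant term vanishes, and the linear term is
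$t\Psi_0(G)$. Since $\delta$ is a derivation with $\delta(A^*)=-(\delta A)^*$,
$$
\delta^2(L_a^*L_a)=(\delta^2L_a)^*L_a-2(\delta L_a)^*(\delta L_a)+L_a^*\,\delta^2L_a.
$$
Hence the quadratic term is $\frac12\sum_a(\delta L_a)^*(\delta L_a)$. By
\eqref{nested}, the expression \eqref{tilted} equals
$$
t\Psi_0(G)+\frac{t^2}2\sum_a[G,L_a]^*[G,L_a]+O\big((kJ|t|)^3\big).
$$
The sum is Lindblad's dissipation function \cite{lindblad}. By \eqref{star} its norm is
at most $C\|g\|_*^2$. The same computation applies to every $\Psi_x$, and since
$\ell\geq R$, at most $C|\Lambda|$ of these act on the support of $G$. Finally,
$\|\dot G-\cL G\|\leq\eta|\Lambda|$ by \eqref{eta} and translation invariance. Adding the
contributions, we get
$$
\|Z_s\|\leq C|\Lambda|\big(|t|\eta+t^2\|g_s\|_*^2+|t|^3R^{6\nu}\big).\qedhere
$$
\end{proof}

\section{Finite times and stationary states}\label{sec:dynamics}

To obtain errors of second order we take $R$ of order $\log(1/|t|)$. The error $\eta$ is
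then a power of $t$, and the extra factor $|t|$ in the last term of \eqref{theta}
absorbs the powers of $R$.

\proofof{Theorem \ref{thm:time}}
Constants may now depend on $T$, $\beta$ and $\Phi$. Each of the two terms on the left of
\eqref{time} is at most $|t|\|m\|$ in absolute value, so it suffices to consider small
$t\neq0$. Let $R=\lceil3\log(1/|t|)\rceil$. For small $t$ we have $R\geq2r$,
$k\geq k_0$, $|t|\leq1/(4kJ)$ and $\eta\leq Ct^2$. By \eqref{tail}, $\|g_s\|_*\leq C$
uniformly in $R$ and $s\leq T$. Hence $\theta\leq Ct^2$, and Lemma \ref{lem:exp} gives,
for $\ell\geq R$,
$$
\big|\log\omega\big(\gamma_T(e^{t\Sigma_\Lambda(m)})\big)-\log\omega(e^{tG_T})\big|
\leq Ct^2|\Lambda|.
$$
The operator $G_T$ is the macroscopic observable of the cube $\Lambda^+=\Lambda+B_R$ for
the interaction $\Theta(x+B_R)=\tau_x(g_T)$. In \eqref{heat}, we estimate the double
commutator by \eqref{star} and the higher ones by \eqref{nested}:
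$$
\|Q(tG_T)\|\leq C\big(t^2\|g_T\|_*^2+(kJt)^4\big)|\Lambda^+|\leq Ct^2|\Lambda^+|.
$$
Apply Lemma \ref{lem:main} in $\Lambda^+$, and let $\ell\to\infty$ with $t$ and $R$ fixed.
By \eqref{pressure}, every limit point of $|\Lambda|^{-1}\log\omega(e^{tG_T})$ is within
$Ct^2$ of $P(tg_T)$. Also $|P(tg_T)-P(t\gamma_T(m))|\leq|t|\eta$. This proves
\eqref{time}. The large deviation bound follows from it as in the proof of Corollary
\ref{cor}(i).
\done

\proofof{Theorem \ref{thm:steady}}
Let $C$ be the constant in \eqref{theta}. Choose first $T$, then $R$, and then
$0<t\leq1/(4kJ)$, so that each of the four numbers
\begin{equation}\label{choices}
\|\gamma_T(m)-\bar m\one\|,\qquad\eta,\qquad CT\eta,\qquad
C\Big(t\int_0^T\|g_s\|_*^2\,ds+t^2TR^{6\nu}\Big)
\end{equation}
is at most $\epsilon/8$. Then $\|g_T-\bar m\one\|\leq\epsilon/4$ and
$\theta\leq t\epsilon/4$. For $\ell\geq\ell_0=R$, Lemma \ref{lem:exp} gives
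$$
\gamma_T\big(e^{\pm t(\Sigma_\Lambda(m)-\bar m|\Lambda|)}\big)
\leq e^{t\epsilon|\Lambda|/2}\one.
$$
Evaluate this in the state $\varphi\circ\gamma_{s-T}$. Chebyshev's inequality gives the
assertion with $c=t\epsilon/2$.

Now suppose that $\|\gamma_s(m)-\bar m\one\|\leq C'e^{-\lambda s}$ with $\lambda>0$. We
can meet the first three conditions in \eqref{choices}, and also have
$\eta\leq e^{-\lambda T}$, with $T$ and $R$ of order $\log(2/\epsilon)$. By \eqref{tail}
and \eqref{eta}, with a new constant $C'$,
$$
\|g_s^{(n)}\|\leq C'\min(e^{-\lambda s},e^{vs-n}),\qquad
\|g_s\|_*\leq C'(1+s)^{2\nu+1}e^{-\lambda s}.
$$
The integral in \eqref{choices} is therefore bounded independently of $\epsilon$. Since
$\epsilon\log^j(2/\epsilon)$ is bounded on $(0,1]$ for each $j$, the choice
$t=c_0\epsilon$ meets the remaining conditions for a sufficiently small constant $c_0$.
\done

\section{Failure of the large deviation principle}\label{sec:failure}

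In this section $\nu=2$. For a spin with orthonormal basis $|0\rangle,|1\rangle,\dots$ let
$$
n=|1\rangle\langle1|,\qquad u=(|0\rangle+|1\rangle)(\langle0|+\langle1|).
$$
Both operators are positive and have nonnegative matrix entries. Let $\xi_0$ be the vector
with all spins in the state $|0\rangle$. A term $n_yu_x$ allows the spin $x$ to flip when
the spin $y$ is excited. Such terms annihilate $\xi_0$, but one additional term $u_x$ can
start a cascade that fills the volume. We count these cascades using a tree, as in
\cite{bouch}.

For a vertex $x$ of a rooted tree, let $N_x$ be the number of its descendants, including
$x$ itself, and let $x'$ be its parent. A tree with $N$ vertices has exactly
$N!/\prod_xN_x$ orderings in which every vertex comes after its parent \cite{knuth}.
Suppose that the vertices are spins, and that $K$ is a self-adjoint matrix such that
\begin{equation}\label{dominate}
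K-u_{\rm root}-\sum_{x\neq{\rm root}}n_{x'}u_x\quad\text{has nonnegative entries.}
\end{equation}
Let $\xi_1$ be obtained from $\xi_0$ by exciting all spins of the tree. Each of the
orderings contributes at least $1$ to $\langle\xi_1,K^N\xi_0\rangle$. Keeping only the term
of order $N$ in the exponential series, we find for $t>0$ that
\begin{equation}\label{cascade}
\langle\xi_0,e^{tK}\xi_0\rangle\geq\langle\xi_1,e^{tK/2}\xi_0\rangle^2
\geq\Big(\frac{(t/2)^N}{\prod_xN_x}\Big)^2.
\end{equation}

\begin{lemma}\label{lem:tree}
The square $\Lambda$ has a nearest neighbor spanning tree, rooted at $o=(0,0)$, with
$\prod_xN_x\leq64^{|\Lambda|}e^{O(\ell\log\ell)}$.
\end{lemma}

\begin{proof}
Let $w(j)$ be the exponent of $2$ in the integer $j$, with $w(0)=\infty$. For
$x=(x_1,x_2)\neq o$, let $x'=x-e_1$ if $w(x_2)\geq w(x_1)$, and $x'=x-e_2$ otherwise. In
both cases $x'\in\Lambda$, so this defines a spanning tree. Call $\max(w(x_1),w(x_2))$ the
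level of $x$. The step from $x$ to $x'$ preserves a coordinate at which the maximum is
attained, so it does not decrease the level.

If $x$ has finite level $j$, its descendants form a connected set on which no coordinate is
divisible by $2^{j+1}$. Hence $N_x\leq4^{j+1}$. At most $2^{1-j}|\Lambda|$ sites have a
finite level of at least $j$. The sum of $j+1$ over the sites of finite level is therefore
at most $|\Lambda|(1+\sum_{j\geq1}2^{1-j})=3|\Lambda|$. The remaining $2\ell-1$ sites have
$N_x\leq\ell^2$.
\end{proof}

If \eqref{dominate} holds for this tree, then \eqref{cascade} gives
\begin{equation}\label{growth}
\langle\xi_0,e^{tK}\xi_0\rangle\geq(t/128)^{2|\Lambda|}e^{-O(\ell\log\ell)}.
\end{equation}
This remains true if we attach a path of at most $\ell$ further spins to $o$ and root the
tree at its other end, because the new vertices have $N_x\leq2\ell^2$. Both examples are
built from
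$$
H^0_\Lambda=\sum_{x,y\in\Lambda,\ |x-y|_1=1}n_yu_x,
$$
where the sum is over ordered pairs. Note that $H^0_\Lambda\geq0$ and $H^0_\Lambda\xi_0=0$.

\proofof{Theorem \ref{thm:failure}}
(i) Let $q=3$ and, for sites $x$ and nearest neighbor pairs $\{x,y\}$, put
$$
\Phi(\{x\})=2u_x,\qquad\Phi(\{x,y\})=(n_y-\tfrac12)u_x+(n_x-\tfrac12)u_y.
$$
Then $H_\Lambda=H^0_\Lambda+\frac12\sum_{x\in\Lambda}b_xu_x$, where $b_x$ is the number of
neighbors of $x$ outside $\Lambda$. Thus $H_\Lambda$ and $H^0_\Lambda$ generate the same
infinite volume dynamics, and $K=H_\Lambda$ satisfies \eqref{dominate}. Since
$H_\Lambda\geq0$, $\langle\xi_0,H_\Lambda\xi_0\rangle=O(\ell)$ and $t\leq\beta$, we have
$P(te_\Phi)\leq\log3$.

Let $D$ be the set of sites outside $\Lambda$ with a neighbor in $\Lambda$, and let
$\Pi=\prod_{y\in D}|2\rangle\langle2|_y$. This projection commutes with every term
$n_yu_x$, and annihilates those that involve a site of $D$. Hence
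$[H,A\Pi]=[H^0_\Lambda,A]\Pi$ for $A\in\cA_\Lambda$. The state
$A\mapsto\omega(A\Pi)/\omega(\Pi)$ on $\cA_\Lambda$ therefore satisfies the KMS condition
for $H^0_\Lambda$, and so it is the Gibbs state of $H^0_\Lambda$. By Jensen's inequality
and \eqref{gibbs2} for the set $D$,
$$
-\log\omega(\Pi)\leq S(\Pi|\omega_D)\leq S(\Pi|\rho_D)+2\beta\|W_D\|=O(\ell).
$$
Using $e^{-\beta H^0_\Lambda}\geq|\xi_0\rangle\langle\xi_0|$ and
$\Tr e^{-\beta H^0_\Lambda}\leq3^{|\Lambda|}$, we obtain
$$
\omega(e^{tH_\Lambda})\geq\omega(e^{tH_\Lambda}\Pi)
\geq e^{-O(\ell)}\,3^{-|\Lambda|}\langle\xi_0,e^{tH_\Lambda}\xi_0\rangle.
$$
By \eqref{growth}, the lower limit in (i) is at least $2\log(t/128)-\log3>\log3$. If
$\omega$ were weak Gibbs, this lower limit would equal $P(te_\Phi)$.

(ii) Put two qubits at each site, with operators $n,u$ and $\tilde n,\tilde u$. Let
$o^*=(\ell-1,0)$, and define
$$
H_\Lambda=H^0_\Lambda+\sum_{x,\,x+2e_1\in\Lambda}\tilde n_{x+2e_1}\tilde u_x+\tilde n_ou_o,
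\qquad M_\Lambda=H_\Lambda+\tilde u_{o^*}.
$$
These operators come from translation invariant interactions of finite range. To see this,
let $A$ be a single site operator, and assign $A_x,-A_x,-A_x,A_x$, respectively, to the sets
$$
\{x\},\quad\{x,x-e_1\},\quad\{x,x-e_2\},\quad\{x,x-e_1,x-e_2\}.
$$
The sum over all such sets contained in $\Lambda$ is $A_o$. Replacing $e_1$ by $-e_1$ gives
$A_{o^*}$. Again $H_\Lambda\geq0$ and $H_\Lambda\xi_0=0$, so
\begin{equation}\label{partition}
1\leq\Tr e^{-\beta'H_\Lambda}\leq4^{|\Lambda|}\qquad\text{for all }\beta'\geq0.
\end{equation}
Consider the chain formed by the second qubits at $o^*,o^*-2e_1,o^*-4e_1,\dots$.

If $\ell$ is even, the chain misses $o$. Neither $H_\Lambda$ nor $M_\Lambda$ couples it to
any other qubit. The two operators agree off the chain, and their parts on the chain have
norm $O(\ell)$. By \eqref{partition},
$$
\rho_\Lambda(e^{tM_\Lambda})\leq e^{O(\ell)}\rho_\Lambda(e^{tH_\Lambda})
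\leq e^{O(\ell)}\,4^{|\Lambda|}.
$$

If $\ell$ is odd, the chain ends at $o$. The term $\tilde n_ou_o$ joins it to the tree of
Lemma \ref{lem:tree} on the first qubits, and $K=M_\Lambda$ satisfies \eqref{dominate} with
the second qubit at $o^*$ as the root. By \eqref{growth} and \eqref{partition},
$$
\rho_\Lambda(e^{tM_\Lambda})\geq4^{-|\Lambda|}\langle\xi_0,e^{tM_\Lambda}\xi_0\rangle
\geq(t/256)^{2|\Lambda|}e^{-O(\ell\log\ell)}.
$$

Since $(t/256)^2>4$, the sequence $|\Lambda|^{-1}\log\rho_\Lambda(e^{tM_\Lambda})$ does not
converge. The variables $M_\Lambda/|\Lambda|$ are uniformly bounded, so by Varadhan's lemma
\cite{dz} a large deviation principle would imply convergence.
\done

\end{document}
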